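\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,fullpage}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\proofbegin}{\noindent{\it Proof.\,\,}}
\newcommand{\proofend}{\hfill$\Box$\bigskip}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{Nonexistence of the low Mach number limit for nonisentropic gas dynamics:
The periodic problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
M\'etivier and Schochet proved that the nonisentropic Euler equations on a torus
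have solutions on a time interval independent of the Mach number, even for
ill-prepared data. They left open whether these solutions converge as the Mach
number tends to zero. We show that in two or more dimensions they need not.
There is a real-analytic datum, independent of the Mach number, for which neither
the density nor the velocity has a limit in the sense of distributions.
Moreover, no sequence of Mach numbers gives convergence for all analytic data.
\end{abstract}

An ideal gas at Mach number $\eps$ obeys the system
\begin{equation}\label{euler}
\rho_t+\dv(\rho u)=0,\qquad
\rho(u_t+u\cdot\nabla u)+\eps^{-2}\nabla p=0,\qquad
S_t+u\cdot\nabla S=0,
\end{equation}
where $\rho$ is the density, $u$ the velocity, $S$ the entropy, and
$p=\rho^\gamma e^S/\gamma$ with $\gamma>1$. Set $\alpha=(\gamma-1)/2$ and
$\sigma=e^{S/\gamma}$, and define $q$ by $(\rho\sigma)^\alpha=1+\alpha\eps q$.
For classical solutions \eqref{euler} becomes
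\begin{equation}\label{sys}
\begin{split}
q_t+u\cdot\nabla q+(\eps^{-1}+\alpha q)\dv u&=0,\\
u_t+u\cdot\nabla u+(\eps^{-1}+\alpha q)\,\sigma\nabla q&=0,\\
\sigma_t+u\cdot\nabla\sigma&=0.
\end{split}
\end{equation}
Data are called well prepared if $\dv u$ and $\nabla q$ are $O(\eps)$.
General, or ill-prepared, data carry sound waves of amplitude $O(1)$ and time
frequency of order $1/\eps$.

The limit $\eps\to0$ is known to exist for well-prepared data \cite{KM,Sch86}.
For ill-prepared data with constant entropy it exists in the whole space
\cite{Ukai} and, as a weak limit, on the torus \cite{Sch94}. For variable entropy,
M\'etivier and Schochet \cite{MS1} obtained bounds uniform in $\eps$ on both
domains. In the whole space, where sound escapes to infinity, they also proved
convergence under a decay condition on the entropy. Alazard \cite{Al} treated
exterior domains.

On the torus sound does not escape. It exerts a mean force on the fluid, and its
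frequencies change as the entropy moves. Formal limit equations were derived in
\cite{BDGL,MS2}. In \cite{MS2} convergence is proved in one dimension, and a generic
averaging theorem is proved for certain finite-dimensional truncations. These works
identify resonances and crossings of the acoustic frequencies as the obstacle; see
also the survey \cite{Sch05}. To our knowledge it has remained open whether the
solutions of \eqref{sys} with a given smooth periodic datum always have a weak limit
in dimension two or more.

We answer this question in the negative. We work on $\T^2$, where $\T=\R/2\pi\mathbb Z$,
with coordinates $(x,y)$, and write $\|\cdot\|_k$ for the $H^k$ norm.

\begin{theorem}[Nonexistence of the Limit]\label{main}
Let $\gamma>1$, $k\ge0$ and $\eta>0$. There are real-analytic $u_0$ and $\sigma_0>0$ with
\[ \|u_0-(0,\sin x)\|_k+\|\sigma_0-1\|_k<\eta, \]
and times $0<t_\flat<T<\eta$, with the following properties. For small $\eps$ the
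solutions $(q^\eps,u^\eps,\sigma^\eps)$ of \eqref{sys} with datum $(0,u_0,\sigma_0)$
are bounded in $C([0,T];H^{20})$, and:
\begin{itemize}
\item[(a)] As $\eps\to0$, the functions $u^\eps$, $\sigma^\eps$ and $\rho^\eps$
converge in distributions on $(0,t_\flat)\times\T^2$.
\item[(b)] For every $t'\in(t_\flat,T]$, none of the three converges in distributions
on $(0,t')\times\T^2$.
\item[(c)] Given any sequence $\eps_m\to0$, there is a residual set of numbers
$\beta>0$ such that, for the datum $(0,u_0,\beta^2\sigma_0)$, conclusion (b) holds
along the sequence $\eps_m$.
\end{itemize}
\end{theorem}

Since $q_0=0$, the datum is independent of $\eps$ in the physical variables too.
Solutions independent of the remaining coordinates give the same result on $\T^d$
for every $d\geq2$.

The proof, completed in Section \ref{proof}, rests on the idea that Keyfitz and
T\i\u{g}lay \cite{KT} used to prove nonuniform dependence on data for periodic gas
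dynamics, following \cite{HM,KoTz}: a change of order $1/n$ in the speed of a wave of
frequency $n$ changes its phase by order one. Here the frequency is $1/\eps$, and
the speed is changed by varying $\eps$ or $\beta$. As in \cite{KT}, we build on an exact
solution carried by the linearly degenerate fields, and we estimate errors in a low
norm and then interpolate.

A weak limit does not see the phase of a fast wave, so we need a way to convert
phase into amplitude. We excite one even and one odd acoustic mode whose
frequencies cross twice. At the first crossing the modes interfere and give the
fluid an impulse of size $\sqrt\eps$, which breaks the symmetry of the entropy.
At the second crossing this asymmetry couples the modes just strongly enough for them
to exchange an amount of energy that does not vanish with $\eps$. The direction of
the exchange depends on their relative phase.

The critical role of couplings of size $\sqrt\eps$, and of the phase accumulated
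between crossings, is classical in the Landau--Zener--St\"uckelberg theory
\cite{Ze,St,Ha}. Takens \cite{Ta} found that crossings can produce many limits in
finite-dimensional constrained systems when the data vary with the small parameter;
see also \cite{Bo}. In our setting the datum is fixed, and the flow has to generate
the coupling itself.

Section \ref{setup} describes the underlying shear flow and its acoustic modes.
Section \ref{exchange} reduces the problem to two modes and proves the main estimate,
Theorem \ref{jump}. Section \ref{conc} discusses the scope of the result.

\section{Acoustic Modes and Lifespan}\label{setup}

For a positive function $\sigma$ let $A_\sigma=-\dv(\sigma\nabla\,\cdot\,)$. We call the
square roots of its positive eigenvalues the \emph{frequencies} of $\sigma$.
The words even and odd refer to the reflection $z\mapsto-z$, where $z=(x,y)$, and
$\langle f\rangle$ denotes the mean of $f$.

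\subsection{A Shear Flow Example}

For every $\eps$ and every $\sigma_0$, system \eqref{sys} has the exact solution
\begin{equation}\label{shear}
q=0,\qquad u=\bar v=(0,\sin x),\qquad \sigma=\bar\sigma(t)=\sigma_0(x,y-t\sin x).
\end{equation}
We take $\sigma_0=1+\kappa s_b$, where $b=(b_0,b_1)$, $|b|\le1/10$, and
\[
s_b=\cos2x+\cos4x+\cos4y+b_0\cos2y+b_1\cos(x+2y)+\cos(2x+2y).
\]
Then $\bar\sigma(t)$ is even for all $t$.

\begin{lemma}[Crossing Lemma]\label{cross}
For every small $\kappa>0$ there is a compact set $\mathcal B$ of parameters $b$ with the
following properties.
\begin{itemize}
\item[(i)] For $b\in\mathcal B$, $\sigma_0$ has a frequency $\lambda\in(0.9,1.1)$ of
multiplicity exactly two, with normalized eigenfunctions $\phi_1$ even and $\phi_2$ odd.
The number $2\lambda$ is not a frequency.
\item[(ii)] For $f=\nabla\phi_1\cdot\nabla\phi_2$ and for
$f=|\nabla\phi_1|^2-|\nabla\phi_2|^2$, the field $f\nabla\sigma_0$ is not a gradient.
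\item[(iii)] Let $\bar g(t)$ be the even frequency of $\bar\sigma(t)$ issuing from
$\lambda$ minus the odd one. One can choose $b\in\mathcal B$ so that, for a number
$t_*>0$ as small as we wish, $\bar g$ vanishes in $[0,2t_*]$ exactly at $0$ and $t_*$, and
$\bar g'(0)>0>\bar g'(t_*)$.
\end{itemize}
\end{lemma}

\proofbegin
Write $\bar\sigma=1+\kappa s$. The positive eigenvalues of $-\Delta$ are $1,2,4,5,\dots$,
and by the min-max principle those of $A_{\bar\sigma}$ differ from them by a factor
$1+O(\kappa)$. For $j=1,2$ the eigenspace of $j^2$ is spanned by $\cos jx$, $\sin jx$,
$\cos jy$, $\sin jy$. The form $\int s\nabla f\cdot\nabla\tilde f$ is diagonal in this
basis, because two different elements have opposite parity or orthogonal gradients.
Since $\langle s\rangle=0$, the perturbed eigenvalues are
\[
j^2\big(1\mp\kappa\langle s\cos2jx\rangle\big)+O(\kappa^2),\qquad
j^2\big(1\mp\kappa\langle s\cos2jy\rangle\big)+O(\kappa^2),
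\]
with the upper sign for cosines. At $t=0$, up to $O(\kappa^2)$, the frequencies near $1$
are therefore $1\mp\kappa/4$ and $1\mp\kappa b_0/4$, and those near $2$ are $2\mp\kappa/2$.
We follow the pair $1\mp\kappa b_0/4$.

In each parity class, the two eigenvalues near $1$ are those of a symmetric matrix
$I+\kappa M(\kappa,b,t)$ with $M$ smooth, and $M(0,b,0)$ has simple eigenvalues.
Hence our two eigenfunctions, and the quotient $\bar g/\kappa$, are smooth in
$(\kappa,b,t)$ near $\kappa=t=0$. At $\kappa=0$ the eigenfunctions are multiples of
$\cos y$ and $\sin y$, and
\[
\bar g/\kappa=-\langle s\cos 2y\rangle
=-\tfrac12\Big(b_0+b_1t+\big(\tfrac12-b_0\big)t^2\Big)+O(t^3).
\]
For small $\kappa$ it follows that $\bar g''(0)\le-\kappa/4$, and that the image of
$b\mapsto(\bar g(0),\bar g'(0))$ contains a neighborhood of the origin. Let
$\mathcal B=\{b:\bar g(0)=0\}$. Then (i) holds, and (iii) holds when $\bar g'(0)$ is
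positive and small.

Finally, as $\kappa\to0$ the two functions in (ii) tend in $C^1$, uniformly in $b$, to
nonzero multiples of $\sin2y$ and $\cos2y$. Since $\partial_xs_b\not\equiv0$, the
curl of $f\nabla s_b$ is nonzero for small $\kappa$.
\proofend

We now fix $\kappa$, as small as Theorem \ref{main} requires, and take $b\in\mathcal B$.

\subsection{Symmetric Form and Acoustic Coordinates}

With $U=(q,u)$, the first two equations of \eqref{sys} read
\begin{equation}\label{abs}
U_t+\eps^{-1}\cL U=-N(U,U),\qquad \cL U=(\dv u,\sigma\nabla q),\qquad
N(U,V)=u\cdot\nabla V+\alpha q\cL V.
\end{equation}
The operator $\cL$ is skew for the inner product
$(U,\tilde U)_\sigma=\int(q\tilde q+\sigma^{-1}u\cdot\tilde u)$. We use the same notation for
velocity fields alone. Integration by parts gives
\begin{equation}\label{energy}
|(N(U,V),V)_\sigma|\le C\|V\|_0^2
\end{equation}
when $U$, $\sigma$ and $1/\sigma$ are bounded in $C^1$.

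Let $\cO$ be a small $L^\infty$ ball about $\sigma_0$, with radius independent of $b$.
By Lemma \ref{cross}(i), each $\sigma\in\cO$ has two frequencies
$\lambda_1,\lambda_2\in(0.9,1.1)$ close to $\lambda$, and
\begin{equation}\label{nonres}
\text{all other frequencies stay a fixed distance from } 0,\ \lambda_j,\ |\lambda_j\pm\lambda_k|.
\end{equation}
Let $\Pi_\sigma$ be the spectral projection of $A_\sigma$ for this pair, let
$e=(\cos y,\sin y)^\intercal$, and let $\Gamma$ be the Gram matrix of $\Pi_\sigma e$.
Define
\[
\phi=\Gamma^{-1/2}\Pi_\sigma e,\qquad
\Lambda=\Big(\int\sigma\nabla\phi_j\cdot\nabla\phi_k\Big)_{j,k}^{1/2},\qquad
\chi=\Lambda^{-1}\phi .
\]
Thus $\phi_1,\phi_2$ is an orthonormal basis of the range of $\Pi_\sigma$, the symmetric
matrix $\Lambda$ has eigenvalues $\lambda_1,\lambda_2$, and $\Lambda(\sigma_0)=\lambda I$.

Write $u=v+\sigma\nabla\psi$ with $\dv v=0$. The map $P_\sigma:u\mapsto v$ is an orthogonal
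projection for $(\cdot,\cdot)_\sigma$. The amplitudes of the two modes are
\[
w=W_\sigma U=\int\big(u\cdot\nabla\chi-iq\phi\big)\in\C^2,\qquad\text{and}\qquad
W_\sigma\cL=i\Lambda W_\sigma .
\]
We obtain an orthogonal decomposition, invariant under $\cL$,
\begin{equation}\label{decomp}
U=\big(\langle q\rangle,v\big)+\big(-\Im w\cdot\phi,\ \sigma\nabla(\Re w\cdot\chi)\big)+R,
\qquad R=Q_\sigma U .
\end{equation}
On the range of the projection $Q_\sigma$, the eigenvalues of $\cL$ are $\pm i$ times the
frequencies other than $\lambda_1,\lambda_2$.

The contour integral formula for $\Pi_\sigma$ and elliptic regularity show that $\phi$ is a
smooth function of $\sigma$ from $\cO$ to $H^1$, and from $\cO\cap H^k$ to $H^{k+1}$ for
$k\ge3$. Correspondingly, $P_\sigma$ and $Q_\sigma$ depend smoothly on $\sigma$ as operators on $L^2$
and on $H^k$. For $\sigma$ bounded in $H^3$ we also have
\begin{equation}\label{DQ}
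\|DQ_\sigma[h]V\|_0\le C\|h\|_0\|V\|_3 .
\end{equation}
Indeed, $DP_\sigma[h]u=-P_\sigma(h\nabla\psi)$, while $D\Pi_\sigma[h]e$ is a contour integral of
$(A_\sigma-\nu)^{-1}\dv\big(h\nabla(A_\sigma-\nu)^{-1}e\big)$, which is bounded in $H^1$ by
$C\|h\|_0$.

The mean force of the sound on the fluid, and the effect of the fluid motion on
$\Lambda$, will be described by
\[
F_{jk}(\sigma)=\tfrac14P_\sigma\big[\sigma(\nabla\chi_j\cdot\nabla\chi_k)\nabla\sigma\big],
\qquad \ell_{jk}(\sigma,v)=-D\Lambda_{jk}(\sigma)[v\cdot\nabla\sigma].
\]
Since $\Lambda(\sigma_0)=\lambda I$ and $\phi$ stays orthonormal,
$D\Lambda_{jk}(\sigma_0)[h]=(2\lambda)^{-1}\int h\nabla\phi_j\cdot\nabla\phi_k$. Therefore
\begin{equation}\label{dual}
\ell_{jk}(\sigma_0,v)=-2\lambda\,\big(v,F_{jk}(\sigma_0)\big)_{\sigma_0}
\qquad\text{if }\dv v=0 .
\end{equation}
By Lemma \ref{cross}(ii), $F_{12}$ and $F_{11}-F_{22}$ are nonzero at $\sigma_0$,
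uniformly for $b\in\mathcal B$.

Let $f^*(z)=f(-z)$ for scalars and $v^*(z)=-v(-z)$ for vector fields. The definitions give
$\phi_1(\sigma^*)=\phi_1(\sigma)^*$ and $\phi_2(\sigma^*)=-\phi_2(\sigma)^*$, and the same for $\chi$. Hence
\begin{equation}\label{equiv}
F_{jj}(\sigma^*)=F_{jj}(\sigma)^*,\qquad \Lambda_{12}(\sigma^*)=-\Lambda_{12}(\sigma),\qquad
\ell_{12}(\sigma^*,v^*)=-\ell_{12}(\sigma,v).
\end{equation}

\subsection{Lifespan and Uniform Estimates}

Our datum is
\begin{equation}\label{datum}
q_0=0,\qquad u_0=\bar v+a\,\sigma_0\nabla(\chi_1+\chi_2),\qquad \sigma_0=1+\kappa s_b,
\end{equation}
with $\chi=\chi(\sigma_0)$ and $0<a\le1$. It is analytic by elliptic regularity. Initially
$v=\bar v$, $w=(a,a)$ and $R=0$.

We use the uniform existence theorem of M\'etivier and Schochet \cite{MS1}.
\emph{Let $s>2$ be an integer, and let $(q_0,u_0,\log\sigma_0)$ range over a bounded subset of
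$H^s(\T^2)$. There are $T_0,\eps_0>0$ such that for $0<\eps\le\eps_0$ the solution of
\eqref{sys} exists on $[0,T_0]$, with $(q,u,\log\sigma)$ uniformly bounded in $C([0,T_0];H^s)$.}
(Their pressure variable is $\eps^{-1}\log(\gamma p)$; bounds for it and for $q$ are
equivalent when $\eps$ is small.) We take $s=20$. Until Section \ref{pass}, all constants are
independent of $b$, $a$ and $\eps$.

Since $\sigma_t$ is bounded, we may decrease $T_0$ so that $\sigma(t)$ and $\bar\sigma(t)$ stay
in the ball concentric with $\cO$ of half its radius. The material derivative of
$u/\sigma=v/\sigma+\nabla\psi$ is a gradient, by \eqref{sys}. Multiplying by $\sigma$ and applying
$P_\sigma$ gives the first of the identities
\begin{equation}\label{slow}
v_t=-P_\sigma\big[u\cdot\nabla v+\sigma\,u\cdot\nabla\nabla\psi\big],\qquad
\langle q\rangle_t=(1-\alpha)\langle q\dv u\rangle ;
\end{equation}
the second is the mean of the equation for $q$. Thus the slow variables
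$Z=(\sigma,v,\langle q\rangle)$ stay in a compact subset of $H^{19}$, and $Z_t$ is bounded in $H^{10}$.

Let $\bar U=(0,\bar v)$. For every $\sigma$ we have $\cL\bar U=0$, $N(\bar U,\bar U)=0$ and
$W_\sigma\bar U=0$. So \eqref{abs} and \eqref{energy} give $\|U-\bar U\|_0\le Ca$, and the
transport equation then gives $\|\sigma-\bar\sigma\|_0\le Ca$. By interpolation,
\begin{equation}\label{near}
\|U-\bar U\|_4+\|\sigma-\bar\sigma\|_4\le Ca^{3/4}.
\end{equation}
Applying $W=W_{\sigma(t)}$ to \eqref{abs}, we find
\begin{equation}\label{weq}
w'=-i\eps^{-1}\Lambda w+f,\qquad f=W_tU-WN(U,U),\qquad |w|+|f|\le Ca .
\end{equation}
To bound $f$, write it as $W_t(U-\bar U)-WN(U,U-\bar U)-WN(U-\bar U,\bar U)$ and
integrate by parts in the middle term.

\section{Exchange of Energy}\label{exchange}

We first show that the two chosen modes carry almost all of the sound. We then
compute the coupling that develops between them and follow them through the crossings.

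\subsection{The Two-Mode Approximation}

A \emph{regular polynomial} is a polynomial in $(w,\bar w)$ whose coefficients are smooth
functions of $Z\in H^{10}$, with $\sigma\in\cO$, taking values in $H^6$ or in $\C$. It is
\emph{unbalanced} if each monomial has different degrees in $w$ and in $\bar w$. Put
\[ \cD G(Z,w)=\frac{d}{d\tau}G(Z,e^{-i\tau\Lambda}w)\Big|_{\tau=0}. \]
By \eqref{weq} and the bound on $Z_t$, a regular polynomial satisfies
\begin{equation}\label{chain}
\eps\frac{d}{dt}G(Z,w)=\cD G(Z,w)+O(\eps)
\end{equation}
along the solution, with the error measured in $H^6$ or in $\C$.

\begin{lemma}[Averaging Lemma]\label{aver}
If $\cN$ is a regular unbalanced polynomial of degree at most three, then
$G=\cD^{-1}\cN$ is regular and $\cN=\eps\,dG/dt+O(\eps)$. In particular,
$\cN\to0$ in distributions.
\end{lemma}

\proofbegin
The operator $\cD$ preserves the space of scalar polynomials homogeneous of degree $j$ in $w$ and $k$ in $\bar w$.
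Its eigenvalues there are $-i$ times a sum of $j$ numbers from $\{\lambda_1,\lambda_2\}$ minus
a sum of $k$ such numbers. If $j\ne k$ and $j+k\le3$, they have modulus at least $0.7$.
So $\cD^{-1}$ is a matrix depending smoothly on $\sigma$, and \eqref{chain} applies.
\proofend

\begin{lemma}[Remainder Estimate]\label{rem}
On $[0,T_0]$ we have $\|R\|_0\le C\eps$ and $\|R\|_4\le C\eps^{3/4}$.
\end{lemma}

\proofbegin
Let $V=U-R$, with velocity component $u_V$. By \eqref{decomp}, $V$ is a polynomial of degree one
in $(w,\bar w)$. From \eqref{abs} and \eqref{DQ},
\[
R_t+\eps^{-1}\cL R=-QN(U,U)+Q_tU=\mathcal F-QN(U,R)+O(\|R\|_0)\quad\text{in }L^2,
\]
where $\mathcal F=-QN(V,V)-DQ[u_V\cdot\nabla\sigma]V$ is a regular polynomial of degree
at most two.

On such polynomials the eigenvalues of $\cD$ are $0$, $\pm i\lambda_j$ and
$i(\pm\lambda_j\pm\lambda_k)$. By \eqref{nonres}, the equation $(\cL+\cD)G=Q\mathcal F$ has a
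solution with values in the range of $Q$, namely
\[
G=\frac1{2\pi i}\oint(\cL+\nu)^{-1}Q\,(\nu-\cD)^{-1}\mathcal F\,d\nu .
\]
The contour consists of small circles around the spectrum of $\cD$. Since
$(\cL+\nu)^{-1}Q$ is expressed through the reduced resolvent of $A_\sigma$ at $-\nu^2$, the
polynomial $G$ is regular.

The function $\tilde R=R-\eps G$ lies in the range of $Q$, and \eqref{chain} gives
\[
\tilde R_t+\eps^{-1}\cL\tilde R=(I-Q)\mathcal F-QN(U,\tilde R)+O(\|\tilde R\|_0+\eps).
\]
Take the product $(\cdot,\cdot)_\sigma$ with $\tilde R$. The terms containing $\cL$ and $I-Q$
vanish. As $\tilde R(0)=O(\eps)$ and $\sigma_t$ is bounded, \eqref{energy} and Gronwall's inequality give
$\|\tilde R\|_0\le C\eps$. The second estimate follows by interpolation with the bound in $H^{19}$.
\proofend

\subsection{Symmetry Breaking}

We use the notation
\[
E_j=|w_j|^2,\qquad n=E_1-E_2,\qquad \zeta=w_1\bar w_2,\qquad J(t)=\int_0^t\Re\zeta,\qquad
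g=\Lambda_{11}-\Lambda_{22}.
\]
The part of $v_t$ in \eqref{slow} that is quadratic in $\psi$ is
\[
-\tfrac12P_\sigma\big[\sigma^2\nabla|\nabla\psi|^2\big]
=\tfrac12P_\sigma\big[\sigma|\nabla\psi|^2\nabla\sigma\big].
\]
Insert \eqref{decomp}, and use Lemma \ref{rem} and the identity
$2\Re w_j\Re w_k=\Re(w_j\bar w_k)+\Re(w_jw_k)$. We find that $Y=(\sigma,v)$ satisfies
\begin{equation}\label{Yeq}
Y_t+v\cdot\nabla Y=\cG(Y,E)+2\Re\zeta\,(0,F_{12})+\cN+O(\eps^{3/4})\quad\text{in }H^3 .
\end{equation}
Here $\cN$ is regular and unbalanced of degree at most two, its velocity component is divergence free, and
\[
\cG(Y,E)=\Big(0,\ -\sigma\nabla A_\sigma^{-1}\operatorname{tr}\big((\nabla v)^2\big)+E_1F_{11}+E_2F_{22}\Big).
\]

The map $\cG$ is smooth in $(Y,E)\in H^3\times\R^2$, with $\dv v=0$, and takes values in $H^3$.
Suppose that $Y^1,Y^2$ are bounded in $H^4$, that their first components stay away from the boundary of $\cO$, and that
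$Y^i_t+v^i\cdot\nabla Y^i=\cG(Y^i,E^i)+f^i$ with $E^i$ bounded. The usual energy estimate for transport
equations then gives
\begin{equation}\label{stab}
\frac{d}{dt}\|Y^1-Y^2\|_3\le C\big(\|Y^1-Y^2\|_3+|E^1-E^2|+\|f^1-f^2\|_3\big).
\end{equation}

\begin{lemma}[Coupling Lemma]\label{coup}
There is a real regular polynomial $G_1$, linear in $(w,\bar w)$, such that
$X=\Lambda_{12}-\eps G_1$ satisfies $|X(0)|\le C\eps$ and
\begin{equation}\label{Xeq}
|X'(t)+k_0J(t)|\le C\Big(t|J(t)|+\int_0^t|J|+\eps^{3/4}\Big).
\end{equation}
The constant $k_0=4\lambda\,(F_{12}(\sigma_0),F_{12}(\sigma_0))_{\sigma_0}$ has a positive lower bound
for $b\in\mathcal B$.
\end{lemma}

\proofbegin
Let $\tilde Y=(\tilde\sigma,\tilde v)=Y-\eps\cD^{-1}\cN-2J\,(0,F_{12}(\sigma))$. By \eqref{Yeq} and
Lemma \ref{aver},
\[
\tilde Y_t+\tilde v\cdot\nabla\tilde Y=\cG(\tilde Y,E)+O(|J|+\eps^{3/4})\quad\text{in }H^3 .
\]
By \eqref{equiv} the reflection $\tilde Y^*$ satisfies an equation of the same form, with the same
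$E(t)$. Since $Y(0)=Y(0)^*$, estimate \eqref{stab} and the last identity in \eqref{equiv} give
\[
|\ell_{12}(\tilde Y)|\le C\|\tilde Y-\tilde Y^*\|_3\le C\Big(\int_0^t|J|+\eps^{3/4}\Big).
\]
Next, $\Lambda_{12}'=-D\Lambda_{12}[u\cdot\nabla\sigma]$ is the sum of $\ell_{12}(Y)$, a regular
polynomial linear in $(w,\bar w)$, and $O(\eps^{3/4})$. Removing the linear term by Lemma \ref{aver}
defines $G_1$ and leaves
\[
X'=\ell_{12}(\tilde Y)+2J\,\ell_{12}\big(\sigma,F_{12}(\sigma)\big)+O(\eps^{3/4}).
\]
By \eqref{dual}, $2\ell_{12}(\sigma,F_{12}(\sigma))=-k_0+O(t)$. Finally, $\Lambda_{12}(\sigma_0)=0$.
\proofend

Since $\Lambda_{12}=X+O(\eps)$, equation \eqref{weq} yields
\begin{equation}\label{bloch}
\zeta'=-\frac i\eps(g\zeta-Xn)+O(a^2),\qquad
n'=-\frac4\eps X\Im\zeta+O(a^2),\qquad (|w|^2)'=O(a^2).
\end{equation}
The initial values are $\zeta=a^2$, $n=0$ and $|w|^2=2a^2$, and $|\zeta|+|n|\le Ca^2$ throughout.

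\subsection{Passage Through the Crossings}\label{pass}

We choose $b$ by Lemma \ref{cross}(iii), with $t_*$ small in terms of the constants
obtained so far, and set $T=2t_*$. We then take $a$ small in terms of $b$, and finally let
$\eps\to0$. From now on $C_0$ denotes a constant independent of $b$, $a$ and $\eps$.
Other constants, including those in $\lesssim$ and $O(\cdot)$, may depend on $b$ but not on $a$ or
$\eps$. We write $\mu=\sqrt\eps$.

By \eqref{near}, $\|g-\bar g\|_{C^1[0,T]}\lesssim a^{3/4}$. Since $g(0)=0$, the function $g$ has
exactly one other zero $t_\eps$ in $[0,T]$. It is positive on $(0,t_\eps)$, and
\begin{equation}\label{gap}
|t_\eps-t_*|\lesssim a^{3/4},\qquad |g'|\lesssim1,\qquad
|g(t)|\gtrsim\delta(t):=\min\{t,|t-t_\eps|\}.
\end{equation}
We need the two Fresnel integrals
\[
J_0=\int_0^\infty\cos\big(\bar g'(0)\tau^2/2\big)\,d\tau>0,\qquad
\Phi=\int_{-\infty}^\infty e^{-i\bar g'(t_*)\tau^2/2}\,d\tau\ne0,
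\]
and the two sets of Mach numbers
\[
\cE^\pm=\big\{\eps\ \text{small}:\ \pm\Im\big(\zeta(t_\eps)\Phi\big)>\tfrac12|\zeta(t_\eps)\Phi|\big\}.
\]

\begin{theorem}[Jump Estimate]\label{jump}
With these choices the following hold.
\begin{itemize}
\item[(i)] On $[0,T]$, $\big|\int_0^t\zeta\big|+|X|+|X'|\lesssim\mu|\log\eps|$.
\item[(ii)] On $[0,T]$, $|\zeta|\ge a^2/2$. Let $\theta_\eps$ be the value at $t_\eps$ of the
continuous argument of $\zeta$ that starts from zero. Then
$\eps\theta_\eps=-\int_0^{t_\eps}g\,dt+O(\mu)$.
\item[(iii)] Suppose that $t_\eps\to t_\flat$ along a sequence $\eps\to0$. Then
$\limsup|n(t)|\le C_0a^2t$ for $0<t<t_\flat$. If the sequence lies in $\cE^\pm$, then for
$0<t_1<t_\flat<t_2\le T$,
\begin{equation}\label{jumpest}
\liminf\ \pm\big(n(t_2)-n(t_1)\big)\ge ca^4-C_0a^2(t_2-t_1),\qquad c>0 .
\end{equation}
\end{itemize}
\end{theorem}

\proofbegin
\emph{The size of the coupling.}
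Where $g\ne0$, the first equation in \eqref{bloch} can be written as
\begin{equation}\label{ibp}
\zeta=\frac{Xn}{g}+\frac{i\eps}{g}\big(\zeta'+O(a^2)\big).
\end{equation}
Fix $K\ge1$ and let $I$ be an interval on which $\delta\ge K\mu$. Integrating by parts and using
\eqref{gap}, we obtain for small $\eps$, with a constant independent of $K$,
\begin{equation}\label{outer}
\Big|\int_I\zeta\Big|\lesssim\frac{a^2\mu}{K}+a^2\int_I\frac{|X|}{\delta}.
\end{equation}
Taking $K=1$, and using $|\zeta|\lesssim a^2$ where $\delta\le\mu$, gives
\begin{equation}\label{Jbound}
\Big|\int_0^t\zeta\Big|\lesssim a^2\mu+a^2\int_0^t\frac{|X|}{\delta+\mu}.
\end{equation}
Together with \eqref{Xeq} this implies
\begin{equation}\label{volt}
|X(t)|\lesssim a^2\mu t+\eps^{3/4}+a^2\int_0^t\frac{(t-s)|X(s)|}{\delta(s)+\mu}\,ds .
\end{equation}
Let $h(t)=(t+\mu)^{1/4}+(t-t_\eps)_+|\log\eps|$. We claim that
\[ \int_0^t\frac{(t-s)h(s)}{\delta(s)+\mu}\,ds\lesssim h(t). \]
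Bound $(\delta+\mu)^{-1}$ by $(s+\mu)^{-1}+(|s-t_\eps|+\mu)^{-1}$. The first term contributes
$O(h(t))$ by direct integration. For the second, use $t-s\le|s-t_\eps|+(t-t_\eps)_+$ and
$\int_0^Th(s)(|s-t_\eps|+\mu)^{-1}ds\lesssim|\log\eps|$. This proves the claim.

For small $\eps$ we have $\eps^{3/4}\le a^2\mu h$. Divide \eqref{volt} by $h(t)$, take the supremum, and
absorb the last term using the smallness of $a$. The result is
\begin{equation}\label{Xbound}
|X(t)|\lesssim a^2\mu h(t).
\end{equation}
Now \eqref{Jbound} and \eqref{Xeq} give (i).

\medskip
\emph{Away from the crossings.}
On an interval $I=[s_1,s_2]$ as above, the imaginary part of \eqref{ibp} turns the second equation in
\eqref{bloch} into
\[ \big|n'+4(X/g)\Re\zeta'\big|\le C_0a^2\big(1+|X/g|\big). \]
By \eqref{gap}, \eqref{Xbound} and (i),
\[ \sup_I|X/g|+\int_I|(X/g)'|\lesssim a^2/K+\mu|\log\eps|^2 . \]
Another integration by parts gives
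\begin{equation}\label{nouter}
|n(s_2)-n(s_1)|\le C_0a^2(s_2-s_1)+Ca^4/K+o(1).
\end{equation}

Where $\delta\le\mu$ we have $|n'|\lesssim a^4/\mu$. So \eqref{nouter} with $K=1$ shows that
$|n|\le C_0a^2T+Ca^4$ on $[0,T]$. Also $|w|^2\ge2a^2-C_0a^2T$. Since $4|\zeta|^2=|w|^4-n^2$, it
follows that $|\zeta|\ge a^2/2$. On $[0,t_\eps]$, equations \eqref{bloch} and \eqref{Xbound} now give
$\Im(\zeta'/\zeta)=-g/\eps+O(1/\mu)$. This proves (ii).

For each fixed $K$, \eqref{Xbound} gives $X=o(\mu)$ on $[0,K\mu]$, so $n(K\mu)=o(1)$. Apply
\eqref{nouter} on $[K\mu,t]$, let $\eps\to0$, and then let $K\to\infty$. This proves the first assertion
in (iii).

\medskip
\emph{The first crossing.}
From here on $K=a^{-1/8}$. Let $(t_c,\nu)$ be either $(0,\bar g'(0))$ or $(t_\eps,\bar g'(t_*))$.
For $|t-t_c|\le K\mu$ we have $g'=\nu+O(a^{3/4})$ and $|X|\lesssim a^2\mu$. Duhamel's formula in
\eqref{bloch} gives, for $|\tau|\le K$ and $t_c+\mu\tau\ge0$,
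\begin{equation}\label{inner}
\big|\zeta(t_c+\mu\tau)-\zeta(t_c)e^{-i\nu\tau^2/2}\big|
\lesssim a^{2+3/4}K^2+a^4K\lesssim a^{5/2}.
\end{equation}
The tails $|\tau|>K$ of the Fresnel integrals are $O(1/K)$. Taking $t_c=0$, we get
$J(K\mu)=a^2\mu\,(J_0+O(a^{1/8}))$. By \eqref{outer} and \eqref{Xbound},
\[
|J(t)-a^2\mu J_0|\lesssim a^{2+1/8}\mu+a^4\mu\big(1+|\log(t_\eps-t)|\big)
\qquad\text{for } K\mu\le t\le t_\eps-K\mu .
\]
By (i), the rest of $[0,t_\eps]$ contributes $o(\mu)$ to the integral of the left side. Thus
\[ \int_0^{t_\eps}|J-a^2\mu J_0|\,dt\lesssim a^{2+1/8}\mu . \]
Integrating \eqref{Xeq}, whose constant does not depend on $b$, we obtain
\begin{equation}\label{Xlower}
-X(t_\eps)\ge a^2\mu\big((k_0-C_0t_*)J_0t_*-Ca^{1/8}\big)\ge\tfrac12k_0J_0t_*\,a^2\mu .
\end{equation}

\medskip
\emph{The second crossing.}
By (i), $X(t)=X(t_\eps)+o(\mu)$ for $|t-t_\eps|\le K\mu$. Inserting \eqref{inner} with $t_c=t_\eps$ in
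the equation for $n$ gives
\[
n(t_\eps+K\mu)-n(t_\eps-K\mu)=-\frac{4X(t_\eps)}{\mu}\Im\big(\zeta(t_\eps)\Phi\big)+O(a^{4+1/8}).
\]
For $\eps\in\cE^\pm$ the leading term has sign $\pm$ and modulus $\gtrsim a^4$, by (ii) and
\eqref{Xlower}. By \eqref{nouter}, the intervals $[t_1,t_\eps-K\mu]$ and $[t_\eps+K\mu,t_2]$ contribute at
most $C_0a^2(t_2-t_1)+O(a^{4+1/8})$. For small $a$ this proves \eqref{jumpest}.
\proofend

\section{Proof of Theorem \ref{main}}\label{proof}

We use the datum \eqref{datum}. The parameters $\kappa$, $t_*$ and $a$, chosen in this order, can each be
taken as small as we wish, which gives the conditions involving $\eta$. They are now fixed.

Every sequence $\eps\to0$ has a subsequence along which $Z$ converges in $C([0,T];H^{10})$,
$E$ converges weak-$*$ in $L^\infty$, $E_1+E_2$ converges uniformly, and $t_\eps$ converges to some
$t_\flat\in(0,T)$. We call the result a \emph{limit state} and keep the same letters for it.
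By \eqref{decomp} and Lemmas \ref{aver} and \ref{rem}, $u^\eps\to v$ in distributions.
Also $\rho^\eps\to1/\sigma$ uniformly. By Theorem \ref{jump}(i), $\zeta\to0$ weak-$*$, so \eqref{Yeq} gives
\begin{equation}\label{limit}
Y_t+v\cdot\nabla Y=\cG(Y,E)\quad\text{on }[0,T],\qquad Y(0)=(\sigma_0,\bar v).
\end{equation}
By \eqref{gap}, $t_\flat$ is the only positive zero of $g(\sigma(t))$.

\begin{lemma}\label{before}
All limit states have the same $t_\flat$ and agree on $[0,t_\flat]$.
\end{lemma}

\proofbegin
Up to $O(\eps^{3/4})$, the mean $\langle q\dv u\rangle$ is a constant multiple of
$\Im(w\cdot\Lambda w)$, which is unbalanced. So \eqref{slow} gives $\langle q\rangle=0$ in the limit.

By \eqref{weq}, before passing to the limit,
\[
E_j'=(-1)^j\,2\eps^{-1}X\Im\zeta+\big[(-1)^j\,2G_1\Im\zeta+2\Re(\bar w_jf_j)\big].
\]
By \eqref{ibp}, the first term equals $(-1)^j2(X/g)(\Re\zeta'+O(1))$. It tends to zero in
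distributions on $(0,t_\flat)$, because $X\to0$ in $C^1$. Up to $O(\eps^{3/4})$, the bracket is a regular
polynomial of degree at most three with no constant term. Its unbalanced part tends to zero, as do its terms in
$\zeta$ and $\bar\zeta$. Only terms linear in $E$ remain, so the limit state satisfies
\[ E'=B(Y)E\quad\text{on }(0,t_\flat). \]
The matrix function $B$ is the same for all limit states. The formula for $f$ in \eqref{weq} shows that it is
smooth on $H^3$. By Theorem \ref{jump}(iii), $E(0+)=(a^2,a^2)$.

This equation, \eqref{limit} and \eqref{stab} show that two limit states agree up to the smaller
of their times $t_\flat$. At that time $g$ vanishes for both, so the two times are equal.
\proofend

Lemma \ref{before} proves (a). It also shows, by Theorem \ref{jump}(ii), that
\begin{equation}\label{phase}
\theta_\eps=-\frac{\Theta+o(1)}{\eps},\qquad \Theta=\int_0^{t_\flat}g(\sigma(t))\,dt>0 .
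\end{equation}
For $\eps>0$ the solution depends continuously on $\eps$ in $C([0,T];H^{10})$, by the standard $L^2$
difference estimate and interpolation. The zero $t_\eps$ is simple and $\zeta$ does not vanish, so
$\theta_\eps$ is continuous in $\eps$ and the sets $\cE^\pm$ are open. If $0<\beta_1<\beta_2$, then by
\eqref{phase} the phases at $\eps/\beta_1$ and $\eps/\beta_2$ differ by more than $2\pi$ for small $\eps$.
Therefore
\begin{equation}\label{dense}
(\eps/\beta_2,\eps/\beta_1)\ \text{ meets both $\cE^+$ and $\cE^-$ for all small }\eps .
\end{equation}
In particular, both sets accumulate at zero.

Let $(\sigma^\pm,v^\pm,E^\pm)$ be any limit states obtained along $\cE^\pm$, and let $t'>t_\flat$.
We claim that $\sigma^+\not\equiv\sigma^-$ on $[0,t']$. In a limit state,
$g'=(\ell_{11}-\ell_{22})(\sigma,v)$. Since $E_1+E_2$ is continuous, \eqref{limit} shows that
$v_t-\frac12n(F_{11}-F_{22})$ is continuous in time. Hence $g''-\omega n$ is continuous, where
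\[
\omega=\tfrac12(\ell_{11}-\ell_{22})\big(\sigma,F_{11}(\sigma)-F_{22}(\sigma)\big).
\]
The function $\omega$ is determined by $\sigma$. By \eqref{dual} it is negative at $t=0$, uniformly in $b$,
and so it is negative on $[0,T]$ because $t_*$ is small.

If $\sigma^+=\sigma^-$ on $[0,t']$, then $n^+-n^-$ agrees there almost everywhere with a continuous
function. But \eqref{jumpest} gives
\[
(n^+-n^-)(t_2)-(n^+-n^-)(t_1)\ge2ca^4-2C_0a^2(t_2-t_1)
\]
for almost all $t_1<t_\flat<t_2$. Letting $t_1,t_2\to t_\flat$ gives a contradiction, which proves the claim.

It follows that $\sigma^\eps$ and $\rho^\eps$ each have two different subsequential limits on
$(0,t')\times\T^2$. The same is true of $u^\eps$. Indeed, $\sigma^\pm$ is transported from $\sigma_0$ by
the Lipschitz field $v^\pm$, so $v^+=v^-$ would imply $\sigma^+=\sigma^-$. This proves (b).

For (c), substitution in \eqref{sys} shows that the solution with Mach number $\eps$ and datum
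$(0,u_0,\beta^2\sigma_0)$ is
\begin{equation}\label{scale}
\big(\beta^{-1}q^{\eps/\beta},\ u^{\eps/\beta},\ \beta^2\sigma^{\eps/\beta}\big).
\end{equation}
For each $M$ and each sign, the set of $\beta>0$ such that $\eps_m/\beta\in\cE^\pm$ for some $m\ge M$ is
open, and it is dense by \eqref{dense}. For $\beta$ in the intersection of all these sets, the sequence
$\eps_m/\beta$ visits both $\cE^+$ and $\cE^-$ infinitely often. The argument for (b) then applies,
and the theorem is proved.

\section{Conclusions}\label{conc}

The uniform bounds of \cite{MS1} provide convergent subsequences. Theorem \ref{main} shows that on the
torus the passage to a subsequence cannot be avoided, and that the subsequence must depend on the datum.
We close with two comments.

\subsection{The Role of Nonuniform Dependence}

In \cite{KT} the shift of phase is detected by the $H^s$ norm and disappears in weaker norms.
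Here it changes the weak limit. By \eqref{dense} there are $\eps_m\to0$ in $\cE^+$ and $\beta_m\to1$
with $\eps_m/\beta_m\in\cE^-$. The data $(0,u_0,\sigma_0)$ and $(0,u_0,\beta_m^2\sigma_0)$ approach each
other in $C^\infty$. Yet by \eqref{scale} the difference of their solutions at the common Mach number
$\eps_m$ does not tend to zero in distributions.

The limit points of $\sigma^\eps$ form a connected set, since $\sigma^\eps$ is continuous in $\eps$ and
relatively compact. Our single datum therefore has a continuum of limits. No averaged system with a uniquely
solvable Cauchy problem can describe them all.

\subsection{Sound, Entropy and the Scope of the Result}

The positive results recalled in the introduction show that the hypotheses of the example cannot be
dispensed with. The limit exists if the entropy is constant, if the data are well prepared, if the flow is
one dimensional, or if sound can escape. In Theorem \ref{main} the variation of the entropy, the amplitude
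of the sound and the time of failure are all arbitrarily small. In particular, there is no time of
convergence that depends only on a Sobolev norm of the datum.

Our data are special, since they are arranged to produce two exact crossings, and we make no claim about
typical data. Each of them has a limit up to the positive time $t_\flat$. We do not know whether some smooth
datum fails to have a limit on every interval $(0,t')$.

\end{document}
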